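# Estimating the Distance to a Metric in Sublinear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

How many entries of an $n\times n$ distance matrix must be changed to make it a metric? We show that this number can be estimated within a constant factor in sublinear time. For an absolute constant $C_0$, $O(n/\varepsilon)$ queries and time suffice to distinguish matrices that are $\varepsilon/C_0$-close to a metric from matrices that are $\varepsilon$-far. Conversely, $\Omega(n/\log n)$ adaptive queries are necessary for every constant gap. Tolerant metric testing therefore has query complexity $\tilde\Theta(n)$, polynomially more than ordinary testing. The algorithm rests on a structure theorem: if $k$ pairs meet every violating triangle, then $6k$ changes repair the whole matrix.

We then consider ultrametrics and tree metrics, where the best testers made $O(1/\varepsilon^2)$ queries. We give a non-adaptive tester with $O(1/\varepsilon^{4/3})$ queries, matching the known lower bound, and an adaptive tester with $O(\log(1/\varepsilon)/\varepsilon)$ queries.

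## 1 Introduction

Algorithms for clustering, routing and similarity search usually assume that their input is a finite metric. This is a symmetric matrix $M$, zero on the diagonal and positive elsewhere, with $M(i,j)\le M(i,k)+M(k,j)$ for all $i,j,k$. Measured data often fail this assumption. A standard measure of the failure is the *metric violation distance* $\mathrm{opt}(M)$, the least number of unordered pairs whose distances must be changed to obtain a metric [GJ17, FRB18]. We call $M$ *$\varepsilon$-far* from a metric if at least $\varepsilon n^2$ entries must change, and *$\varepsilon$-close* if at most $\varepsilon n^2$ changes suffice.

Bao, Kannan and Waingarten [BKW25] showed that $O(n^{2/3}/\varepsilon^{4/3})$ queries distinguish metrics from $\varepsilon$-far matrices. They proposed their tester as a fast filter to run before a costly repair algorithm. Such a filter should accept matrices that are nearly metrics, since these are the ones worth repairing. A tester that rejects on seeing one violated triangle does not do so. The task calls for a *tolerant* tester [PRR06], that is, an estimate of $\mathrm{opt}(M)$.

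For constant $\varepsilon$, we determine the cost of a constant-factor estimate up to one logarithm. We also close the gap that [BKW25] left for ultrametrics and tree metrics.

### 1.1 Our Contributions

**Tolerant Testing of Metrics.** We know of no earlier sublinear algorithm for this problem. Even with the whole matrix available, the best ratio we know of in the literature is $O(\log n)$, in time $O(n^3)$ [CFLM22].

**Theorem 1 (Tolerant Metric Testing—Upper Bound).** *There is an absolute constant $C_0$ for which the following algorithms exist. Each has query access to $M$ and succeeds with probability at least $2/3$.*

- *Given $\varepsilon\in(0,1)$, the first accepts if $M$ is $\varepsilon/C_0$-close to a metric and rejects if $M$ is $\varepsilon$-far. It uses $O(n/\varepsilon)$ queries and time.*
- *The second estimates $\mathrm{opt}(M)$ within a factor $C_0$, in expected time $O\big(n^3/(\mathrm{opt}(M)+1)\big)$.*

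**Theorem 2 (Tolerant Metric Testing—Lower Bound).** *Fix $0<\varepsilon_1<\varepsilon_2\le 1/500$. Any algorithm that distinguishes $\varepsilon_1$-close from $\varepsilon_2$-far matrices makes $\Omega(n/\log n)$ queries, even if it is adaptive and has two-sided error. This holds for integer entries of size $O(n^2)$.*

So for all fixed $\varepsilon_2\le1/500$ and $0<\varepsilon_1\le\varepsilon_2/C_0$, the query complexity is $\tilde\Theta(n)$.

Theorem 1 is possible because $\mathrm{opt}(M)$ is governed by triangles alone. Let $\tau(M)$ be the least size of a set of pairs that meets every violating triangle. Let $\nu(M)$ be the largest number of edge-disjoint violating triangles.

**Theorem 3 (Triangles Determine the Distance).** *For every symmetric matrix $M$ with zero diagonal and positive off-diagonal entries,*
$$\nu(M)\le\tau(M)\le \mathrm{opt}(M)\le 6\,\tau(M)\le 18\,\nu(M).$$

Only the third inequality needs proof. The difficulty is that a repair must also destroy long violating cycles, and these can survive the removal of all violating triangles. The proof is constructive.

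**Tree Metrics and Ultrametrics.** Here a tree metric may place two points at the same node. With injective placements, $\Omega(\sqrt n)$ queries are needed [PR03, TT26].

**Theorem 4 (Testing Tree Metrics and Ultrametrics—Upper Bound).** *For $\varepsilon\in(0,1/2)$, ultrametrics and tree metrics each have*

- *a non-adaptive one-sided $\varepsilon$-tester with $O(1/\varepsilon^{4/3})$ queries, and*
- *a two-round one-sided $\varepsilon$-tester with $O(\log(1/\varepsilon)/\varepsilon)$ queries.*

The first bound matches the $\Omega(1/\varepsilon^{4/3})$ lower bound of [BKW25] for such testers. The second is within a logarithm of the trivial $\Omega(1/\varepsilon)$ bound.

**What Remains Open.** We do not determine the adaptive complexity of ordinary, non-tolerant metric testing. For constant $\varepsilon$, the published bounds are $\Omega(\sqrt{n/\log n})$ [TT26] and $O(n^{2/3})$ [BKW25]. We have not optimized $C_0$, and we do not know the best dependence on $\varepsilon$ in Theorem 1.

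### 1.2 Related Work

Parnas and Ron [PR03] began the study of testing metric properties, with $O(1/\varepsilon^6)$-query testers for ultrametrics and tree metrics. This was improved to $\tilde O(1/\varepsilon^2)$ in [BKW25], and to $O(1/\varepsilon^2)$ by Tan and Teske [TT26]. Two-valued ultrametrics are disjoint unions of cliques. For that special case, Goldreich and Ron [GR11] proved the bounds $\Theta(1/\varepsilon^{4/3})$ and $\tilde\Theta(1/\varepsilon)$, which Theorem 4 extends to arbitrary trees.

The work closest to Theorem 3 is [TT26], which asks when a partial matrix with few holes and no local violation can be completed cheaply. This *completion stability* is proved there for ultrametrics, tree metrics and metrics of bounded aspect ratio, but not for general metrics. Theorem 3 supplies the general case with a linear bound. Charging repairs to violating triangles goes back to pivoting for correlation clustering [ACN08]. For metrics, pivoting gives the $O(\log n)$ ratio of [CFLM22]. See [BLL+26] for parameterized algorithms.

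Our estimator follows the line of sublinear algorithms for maximum matching [NO08, YYI09, Beh21]. In particular, it borrows from [KMNT20] the idea of exploring neighbors gradually and stopping early. Our lower bound uses the moment-matching method for counting distinct elements [RRSS09, VV11, WY19]. The quadratic identity in its construction is the one behind Behrend's sets and Strassen's degeneration of matrix multiplication [Str87]. Hard instances for ordinary metric testing at constant $\varepsilon$ appear in [TT26].

### 1.3 Technical Overview

**From Triangles to a Repair.** Delete a set $F$ of pairs meeting all violating triangles. We would like to use shortest-path distances in what remains, but long paths may undercut many entries. Such a path must pass through a wedge $p,q,r$ with $pr\in F$.

For each $r$ we solve an assignment problem and lengthen the edges into $r$ by its dual prices. Afterwards each deleted pair $pr$ has *two* equally short wedges, whose midpoints serve no other deleted pair at $r$. Now fix a destination. Every point whose entry is undercut produces two points whose entries are undercut or deleted, and no point is produced twice. So undercut entries are no more numerous than deleted ones. This use of an optimizer was suggested by Petridis's proof of Plünnecke's inequality [Pet12].

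**Tolerant Testing Upper Bound.** It remains to estimate $\tau(M)$. Each pair runs a process that samples triangles through it and recursively runs the processes of their other sides. A process dies when its recursive work exceeds a fixed fraction of its age, so its cost is linear in its age. The death probabilities yield both a triangle cover and a fractional triangle packing, of comparable sizes.

**Tolerant Testing Lower Bound.** We give hidden positions to a quarter of the points, so that $\mathrm{opt}(M)$ is proportional to the number of distinct positions. A query reveals at most two positions.

**Tree Metric and Ultrametric Testing Upper Bound.** Every point near a violating triple creates another violating triple. This spreads violations through balls, which a tester can sample either by birthday collisions or by taking a nearest neighbor.

## 2 Preliminaries

A matrix is *clean* if it is symmetric, zero on the diagonal and positive elsewhere. A triangle $\{i,j,k\}$ is *violating* if one side is longer than the sum of the other two. A *cover* is a set of pairs containing a side of every violating triangle. The pairs changed by any repair form a cover, and so do the sides of a maximal edge-disjoint family of violating triangles. This gives the easy inequalities of Theorem 3. Arithmetic operations, comparisons and random draws take unit time.

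We assume that inputs are clean, which costs only constant factors. Call an entry of an arbitrary matrix $M$ *defective* if it is a nonzero diagonal entry, or belongs to an asymmetric or non-positive off-diagonal pair. Let $M^\circ$ reset these $b$ entries to $0$ on the diagonal and to $1$ elsewhere. If $\delta(\cdot)$ counts the entries that must be changed to reach a metric, then $b\le2\delta(M)$, and so
$$\delta(M)\le b+\delta(M^\circ)\le5\delta(M).$$
The number $b$ is estimated by sampling entries. Likewise, a one-sided tester can first check $O(1/\varepsilon)$ random entries for defects. For tree metrics, zero entries are not defects.

## 3 Tolerant Metric Testing Upper Bound: Theorem 1

The algorithm runs the following process on random pairs. Every process has its own independent randomness.

> **The Process Sub-routine.**
>
> **Input:** A pair $e$, and query access to $M$.
>
> Set $S=0$. In round $i=1,2,\dots$:
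>
> 1. Draw $k\in[n]$ uniformly. If $e\cup\{k\}$ is not a violating triangle, end the round.
> 2. Otherwise start new processes for the other two sides of the triangle, and repeat:
>    - (a) Increase $S$ by one. If $3S\ge i$, this process *dies*.
>    - (b) Run the next round of both new processes. If either dies, discard both and end round $i$.

During round $i$, a child runs its round $j$ only when $j\le S<i/3$. So the recursion is well founded. Let $T_e\in\{1,2,\dots,\infty\}$ be the round in which the process for $e$ dies, and put
$$x_e=\Pr[T_e\le3n],\qquad X=\sum_e x_e.$$

**Lemma 3.1 (Process Lemma).** *Running $3n$ rounds of a process takes $O(n)$ queries and time. Moreover, $\tau(M)/2\le X\le90\,\tau(M)$.*

*Proof of Theorem 1 assuming Lemma 3.1 and Theorem 3.* We have $\mathrm{opt}(M)/12\le X\le90\,\mathrm{opt}(M)$. The process of a uniformly random pair dies within $3n$ rounds with probability $\xi=X/\binom n2$.

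If $M$ is $\varepsilon$-far, then $\xi\ge\varepsilon/12$. If $M$ is $\varepsilon/2400$-close and $n\ge10$, then $\xi\le\varepsilon/24$. By the Chernoff bound, $O(1/\varepsilon)$ random pairs distinguish these cases.

For the second algorithm, sample pairs until the first death. If this takes $G$ samples, output $\binom n2/G$. If none of the first $36\binom n2$ samples dies, output $0$. When $\mathrm{opt}(M)=0$, no process dies. Otherwise $3/\xi\le36\binom n2$, and $1/(10\xi)\le G\le3/\xi$ with probability at least $2/3$. The expected number of samples is $O(n^2/(\mathrm{opt}(M)+1))$. ∎

### 3.1 The Process Sub-routine: Proof of Lemma 3.1

**Cost.** We claim that the first $i$ rounds of a process involve at most $3i$ rounds in total, counting all descendants. Step (b) is executed fewer than $i/3$ times, so the children run fewer than $2i/3$ rounds of their own. By induction the total is at most $i+3\cdot 2i/3=3i$. Each round accounts for $O(1)$ queries and time.

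**The Lifetime of a Process.** Fix $e$. Let $Z_i=0$ if round $i$ draws no violating triangle. Otherwise let $Z_i$ be the smaller of the two children's lifetimes, were they run indefinitely. The $Z_i$ are independent copies of one random variable $Z$, and
$$T_e=\min\{i: 3(Z_1+\dots+Z_i)\ge i\}. \tag{1}$$
Write $p_e(j)=\Pr[T_e>j]$ and $\mu_e(m)=\mathbb E\min(Z,m)$. For every integer $j\ge0$,
$$\mu_e(j+1)-\mu_e(j)=\Pr[Z>j]=\frac1n\sum_{t\supset e}p_{e'}(j)\,p_{e''}(j). \tag{2}$$
Here $t$ ranges over the violating triangles containing $e$, and $e',e''$ are the other sides of $t$.

**Claim 3.2.** *For all $m\ge0$, we have $1-3\mu_e(m)\le p_e(m)\le \exp(1-\mu_e(m)/2)$. Also $x_e\le3\mu_e(n)$.*

*Proof.* Assume $m\ge1$, and let $W_i=\min(3Z_i,m)$. By (1), $T_e\le m$ exactly when $W_1+\dots+W_i\ge i$ for some $i\le m$. The averages $(W_1+\dots+W_i)/i$, taken for $i=m,\dots,1$, form a non-negative martingale. Doob's maximal inequality gives
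$$1-p_e(m)\le\mathbb E W_1.$$
The right side is at most $3\mu_e(m)$, and it equals $3\mu_e(n)$ when $m=3n$.

Survival for $m$ rounds implies $\sum_{i\le m}W_i/m<1$. Since $\exp(-u)\le1-u/2$ on $[0,1]$, Markov's inequality gives
$$p_e(m)\le \exp(1)\big(\mathbb E\exp(-W_1/m)\big)^m\le\exp(1-\mathbb EW_1/2).$$
Finally, $\mathbb EW_1\ge\mu_e(m)$. ∎

**A Cover.** Let $e,e',e''$ be the sides of a violating triangle, and suppose $x_{e'},x_{e''}\le1/2$. By (2), each round of $e$ has $Z_i>n$ with probability at least $1/(4n)$. One such round among the first $3n$ forces death. Hence $x_e\ge1-\exp(-3/4)>1/2$. The pairs with $x_e>1/2$ therefore form a cover, and $\tau(M)\le2X$.

**A Fractional Packing.** Give each violating triangle $t$ the weight
$$y_t=\frac1n\sum_{j=0}^{n-1}\ \prod_{e\subset t}p_e(j).$$
By (2), the total weight on the triangles through $e$ is
$$\mathrm{load}(e)=\sum_{j=0}^{n-1}p_e(j)\big(\mu_e(j+1)-\mu_e(j)\big).$$
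The increments of $\mu_e$ lie in $[0,1]$. Claim 3.2 and comparison with integrals give
$$\mathrm{load}(e)\ge\int_0^{\mu_e(n)}\max(0,1-3u)\,du\ge\frac{\min(1,3\mu_e(n))}6\ge\frac{x_e}6$$
and
$$\mathrm{load}(e)\le\int_0^\infty\min\Big(1,\exp\big(1-\tfrac{u-1}2\big)\Big)\,du=5.$$
If $F$ is a minimum cover, then
$$X\le6\sum_e\mathrm{load}(e)=18\sum_ty_t\le18\sum_{e\in F}\mathrm{load}(e)\le90\,\tau(M).\qquad∎$$

### 3.2 From a Cover to a Metric: Proof of Theorem 3

Fix a cover $F$, and let $K$ be the largest entry of $M$. For a point $r$, put
$$F(r)=\{p:pr\in F\},\qquad N(r)=\{q\ne r:qr\notin F\}.$$
Any three points spanning no pair of $F$ satisfy the triangle inequality.

**Lemma 3.3 (Creating Ties).** *For each $r$ there are lengths $\ell(q,r)\ge M(q,r)$ for $q\in N(r)$, with strict inequality for at most $2|F(r)|$ points $q$, such that the following holds. For $p\in F(r)$, let*
$$\pi_r(p)=\min_{q\in N(p)\cap N(r)}\big(M(p,q)+\ell(q,r)\big).$$
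*Every $p$ with $\pi_r(p)<K$ has two distinct* partners at $r$, *both attaining this minimum. No point is a partner at $r$ of two different points.*

*Proof.* Form an assignment problem with two copies of each $p\in F(r)$. The items are the points of $N(r)$ and $2|F(r)|$ dummies. A copy of $p$ may take $q\in N(p)\cap N(r)$ at cost $M(p,q)+M(q,r)$, or any dummy at cost $K$. Choose a minimum-cost assignment of distinct items to all copies.

Linear programming duality for bipartite matching gives prices $\lambda\ge0$ on the items, with two properties. Unassigned items have price zero. Each copy receives an item minimizing cost plus price among the items it may take.

Set $\ell(q,r)=M(q,r)+\lambda(q)$. At most $2|F(r)|$ prices are positive. If $\pi_r(p)<K$, neither copy of $p$ receives a dummy, and the two items they receive are its partners. ∎

Regard $\ell(q,r)$ as the length of an arc from $q$ to $r$. Fix a destination $s$, and let $D(v)$ be the length of a shortest directed path from $v$ to $s$, or $\infty$ if there is none. For $p\in N(s)$, define
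$$D^*(p)=\min_{q\in N(p)}\big(M(p,q)+D(q)\big).$$
Thus $D^*$ does not charge the price of the first arc, and $D^*(p)\le D(p)$. Let
$$\mathrm{Bad}(s)=\{p\in N(s):D^*(p)<M(p,s)\}.$$

**Lemma 3.4 (Few Shortcuts).** *For every $s$, $|\mathrm{Bad}(s)|\le|F(s)|$.*

*Proof of Theorem 3 assuming Lemma 3.4.* Let $H$ be the graph of pairs outside $F$ that were lengthened in neither direction. It omits at most $|F|+\sum_r2|F(r)|=5|F|$ pairs. Let $d$ be the shortest-path distance in $H$ under the weights $M$, truncated at $K$. Then $d$ is a metric, and $d\le M$ on the edges of $H$.

Suppose $ps\in H$ and $d(p,s)<M(p,s)$. Then a path of unlengthened edges between $p$ and $s$ is shorter than $M(p,s)$. So $p\in\mathrm{Bad}(s)$ and $s\in\mathrm{Bad}(p)$. There are at most $\frac12\sum_s|F(s)|=|F|$ such pairs. In total, $d$ differs from $M$ on at most $6|F|$ pairs. ∎

*Proof of Lemma 3.4.* Order the points by increasing $D$, breaking ties arbitrarily. For $v\ne s$ with $D(v)<\infty$, the *parent* of $v$ is the first $r\in N(v)$ in this order with $D(v)=\ell(v,r)+D(r)$. Lengths are positive, so a parent precedes its child.

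Let $p\in\mathrm{Bad}(s)$. Call $q\in N(p)$ *optimal* if it attains $D^*(p)$. An optimal point cannot be $s$, so it has a parent. Choose an optimal $q$ whose parent $r$ is as early as possible. Then
$$D^*(p)=M(p,q)+\ell(q,r)+D(r). \tag{3}$$

*The pair $pr$ lies in $F$.* First, $r\ne p$, because $D(r)<D^*(p)\le D(p)$. Suppose $pr\notin F$. The triangle inequality on $\{p,q,r\}$ and (3) give $M(p,r)+D(r)\le D^*(p)$. So $r$ is itself optimal, and its parent precedes $r$. This contradicts the choice of $q$.

By (3), $\pi_r(p)\le D^*(p)<K$. So $p$ has two partners at $r$. Let $q'$ be either one.

*The partner $q'$ determines $p$.* We have
$$D^*(p)\le M(p,q')+D(q')\le M(p,q')+\ell(q',r)+D(r)=\pi_r(p)+D(r)\le D^*(p).$$
Equality holds throughout. So $q'$ is optimal, and $D(q')=\ell(q',r)+D(r)$. The latter shows that the parent of $q'$ is no later than $r$. The choice of $q$ shows that it is no earlier. Hence $r$ is the parent of $q'$, and $p$ is the unique point having $q'$ as a partner at $r$.

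*The partner $q'$ lies in $F(s)\cup\mathrm{Bad}(s)$.* Being optimal, $q'\ne s$. If $q'\notin F(s)$, then $\{p,q',s\}$ spans no pair of $F$, and
$$M(p,q')+D(q')=D^*(p)<M(p,s)\le M(p,q')+M(q',s).$$
So $D^*(q')\le D(q')<M(q',s)$, which means $q'\in\mathrm{Bad}(s)$.

We have found $2|\mathrm{Bad}(s)|$ distinct points in $F(s)\cup\mathrm{Bad}(s)$, and the lemma follows. ∎

## 4 Tolerant Metric Testing Lower Bound: Theorem 2

Let $N=\lfloor n/4\rfloor$ and $\Gamma=100N^2$. Take a set $A$ of $N$ points, a set $B$ labeled $1,\dots,N$, and a set $C$ labeled $1,\dots,2N$. At most three points are left over. Each $a\in A$ has a hidden *position* $z_a\in P=\{N+1,\dots,2N\}$. For $a\in A$, $b\in B$ and $c\in C$, set
$$M(a,b)=2\Gamma+2(b-z_a)^2-z_a^2,\qquad M(a,c)=2\Gamma+2(c-z_a)^2-z_a^2,$$
$$M(b,c)=4\Gamma-4bc+1.$$
All other off-diagonal entries equal $3\Gamma$.

**Claim 4.1.** *If the points of $A$ occupy $k$ distinct positions, then $\mathrm{opt}(M)=kN$.*

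*Proof.* Up to an error of $0.08\,\Gamma$ per side, a triangle that does not meet all of $A,B,C$ has sides $\Gamma$ times $(3,2,2)$, $(3,4,4)$ or $(3,3,x)$ with $x\in\{2,3,4\}$. None of these is violating. For the other triangles only one inequality is at risk, and
$$M(a,b)+M(a,c)-M(b,c)=2(b+c-z_a)^2-1.$$
So $\{a,b,c\}$ is violating exactly when $b+c=z_a$.

One representative from each occupied position gives $kN$ edge-disjoint violating triangles. Conversely, lowering $M(b,c)$ by one for the $kN$ pairs with $b+c$ occupied produces a metric. ∎

Set $R=2/\varepsilon_1\ge1000$, $L=\lceil2\log_2N\rceil$ and $\Lambda=2RL^2$.

**Lemma 4.2 (Matching Moments).** *There are distributions $\mathcal D_{\rm yes},\mathcal D_{\rm no}$ on $[0,\Lambda]$ with the same first $L$ moments. Their common mean lies in $[1/2,15]$, and*
$$\Pr_{m\sim\mathcal D_{\rm yes}}[m>0]\le15/R,\qquad\Pr_{m\sim\mathcal D_{\rm no}}[m=1]\ge1/2.$$

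*Proof.* Take the nodes $1$, $R$ and $2Rj^2$ for $1\le j\le L$. For a node $x$, let $w_x=\prod_{y\ne x}y/(y-x)$, where the product runs over the other nodes. By Lagrange interpolation,
$$f(0)=\sum_xw_xf(x)\qquad\text{for every polynomial $f$ of degree at most }L+1. \tag{4}$$
Clearly $w_1\ge1$. Since $\prod_j(1-1/(2j^2))\ge1/4$, we have $|w_R|\le4/(R-1)\le8/R$. For $x=2Rj^2$,
$$|w_x|=\frac1{x-1}\cdot\frac1{2j^2-1}\cdot\frac{2(L!)^2}{(L-j)!\,(L+j)!}\le\frac4{xj^2}.$$
Hence $\sum_{x\ne1}x|w_x|\le15$, and $\beta=\sum_{w_x<0}|w_x|\le15/R$.

Let $\mathcal D_{\rm no}$ give mass $w_x/(1+\beta)$ to each node with $w_x>0$. Let $\mathcal D_{\rm yes}$ give mass $1/(1+\beta)$ to $0$, and mass $|w_x|/(1+\beta)$ to each node with $w_x<0$. By (4), both are probability distributions and their moments agree. The mean of $\mathcal D_{\rm yes}$ is at most $15$, and the mean of $\mathcal D_{\rm no}$ is at least $w_1/(1+\beta)\ge1/2$. ∎

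**Description of the Two Inputs.** Draw weights $m_z$ for $z\in P$ independently, either all from $\mathcal D_{\rm yes}$ or all from $\mathcal D_{\rm no}$. Then draw the positions $z_a$ independently, with probabilities proportional to the weights. Each weight has variance at most $15\Lambda=o(N)$. So in both cases $N/4\le\sum_zm_z\le16N$ with probability $1-o(1)$. On the negligible event that all weights vanish, choose the positions arbitrarily.

In the first case, at most $16N/R$ weights are positive with probability $1-o(1)$. By Claim 4.1, changing $32N^2/R\le\varepsilon_1n^2$ entries then gives a metric.

In the second case, at least $N/3$ weights equal $1$ with probability $1-o(1)$. Each such position is occupied with probability at least $1-\exp(-1/16)\ge1/17$. By the bounded differences inequality, at least $N/60$ positions are occupied with probability $1-o(1)$. Then $N^2/30\ge n^2/500$ entries must change, for large $n$.

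*Proof of Theorem 2.* Reveal the position of a point of $A$ when the algorithm first touches it. Given the weights, the positions are independent and identically distributed. So an algorithm with $q$ queries can be simulated from $2q$ samples of the position distribution.

Let $\phi=L/(4e\Lambda)=\Theta(1/\log n)$, and consider a sample whose size is Poisson with mean $\phi\sum_zm_z$. The numbers of occurrences of the positions are independent. Each is Poisson with a random mean $\theta=\phi m_z\le\phi\Lambda$. Expand
$$\frac{e^{-\theta}\theta^k}{k!}=\sum_{r\ge k}\frac{(-1)^{r-k}\theta^r}{k!\,(r-k)!}.$$
The terms with $r\le L$ have the same expectation in the two cases. So the two laws of a single count are within total variation distance
$$\sum_{r>L}\frac{(2\phi\Lambda)^r}{r!}\le\sum_{r>L}\Big(\frac{2e\phi\Lambda}r\Big)^r\le2^{-L}\le N^{-2}.$$
Given the counts, the order of the sample is uniform. The laws of the two samples are therefore within distance $1/N$.

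With probability $1-o(1)$, the sample has at least $\phi N/8$ elements. An algorithm with $q\le\phi N/16$ thus distinguishes the two inputs with advantage $o(1)$. ∎

## 5 Ultrametric and Tree Metric Testing Upper Bound: Theorem 4

In this section a triple is *violating* if its largest distance is attained only once. A clean matrix is an ultrametric exactly when it has no violating triple. Both ultrametric testers reject only on seeing such a triple, so we need only prove soundness. Assume that $M$ is $\varepsilon$-far from an ultrametric, and write $B(x,r)=\{y:M(x,y)\le r\}$.

### 5.1 Spreading the Violations

A linear packing bound for ultrametrics is known [TT26]. It also follows from Theorem 3.

**Lemma 5.1.** *$M$ has at least $\varepsilon n^2/36$ edge-disjoint violating triples.*

*Proof.* Replace the $j$-th smallest off-diagonal value of $M$ by $n^j$. The violating triangles of the new matrix are exactly the violating triples of $M$. Let $\nu$ be their packing number. By Theorem 3, some metric agrees with the new matrix on a graph $H$ that omits at most $18\nu$ pairs.

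No cycle of $H$ has a unique longest edge, since that edge would exceed the sum of the others. Let $d(i,j)$ be the minimum, over paths from $i$ to $j$ in $H$, of the largest $M$-value on the path. If there is no path, use the largest entry of $M$. Then $d$ is an ultrametric that agrees with $M$ on $H$. Hence $36\nu\ge\varepsilon n^2$. ∎

For a triple $t$ in this packing, let $r_t$ be its second largest distance. Let $Y_t$ be a largest ball $B(x,r_t)$ with $x\in t$, and put $b_t=|Y_t|$.

**Claim 5.2.**

1. *For every $y\in Y_t$ there are $x,z\in t$ with $M(x,y)\le r_t$, such that $x,y,z$ are distinct and exactly two of their distances are at most $r_t$. In particular, $\{x,y,z\}$ is violating.*
2. *For every $b$, each point lies in at most $b$ packed triples with $b_t\le b$.*

*Proof.* Join two points when their distance is at most $r_t$. Then $t$ is an induced path. If $y\in t$, let $x$ be a neighbor of $y$ on the path and $z$ the third point. If $y\notin t$ is joined to all of $t$, let $x,z$ be the ends of the path. Otherwise, some edge $xz$ of the path has $y$ joined to $x$ but not to $z$.

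For the second item, fix $x$. Each such triple containing $x$ has another point within distance $r_t$ of $x$. These points are distinct, by edge-disjointness. They all lie in the largest of the balls $B(x,r_t)$, which has size at most $b$. ∎

By the second item, at most $\varepsilon n^2/72$ triples have $b_t\le\varepsilon n/24$. Discard them and call the remaining family $\mathcal T$, so $|\mathcal T|\ge\varepsilon n^2/72$.

There are six ordered pairs in a triple. So for each $t\in\mathcal T$ there are $x_t,z_t\in t$ and a set $W_t\subseteq B(x_t,r_t)$ of size at least $b_t/6$, such that $\{x_t,y,z_t\}$ is violating for all $y\in W_t$.

Below, $\kappa$ is a sufficiently large constant.

### 5.2 The Adaptive Tester

> **The NearestNeighbor Tester.** For each power of two $m\le12/\varepsilon$, run $\lceil\kappa/(\varepsilon m)\rceil$ independent trials:
>
> 1. Draw a point $x$ and $m$ further points. Let $y$ be one of the $m$ that is nearest to $x$.
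> 2. Draw $m$ more points $z$, and reject if some $\{x,y,z\}$ is violating.

This takes two rounds and $O(\log(1/\varepsilon)/\varepsilon)$ queries.

Let $\mathcal T_1$ consist of the triples with $b_t>n/4$. For $m\ge2$, let $\mathcal T_m$ consist of those with $n/(4m)<b_t\le n/(2m)$. The classes used by the tester partition $\mathcal T$.

Consider a trial at scale $m$, and a triple $t\in\mathcal T_m$ with $x_t=x$. If exactly one of the $m$ points falls in $B(x,r_t)$, then it is $y$. Hence
$$\Pr[y\in W_t]\ge m\cdot\frac{|W_t|}n\Big(1-\frac{b_t}n\Big)^{m-1}\ge\frac1{48}.$$

Given $x$ and $y$, let $Z=\{z_t:t\in\mathcal T_m,\ x_t=x,\ y\in W_t\}$. Different triples contribute different points, and $|Z|\le n/m$ by Claim 5.2. So the second step hits $Z$ with probability at least $m|Z|/(2n)$.

Averaging over $x$ and $y$, the trial rejects with probability at least $m|\mathcal T_m|/(96n^2)$. All trials fail with probability at most $\exp\big(-\kappa|\mathcal T|/(96\varepsilon n^2)\big)\le1/3$. ∎

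### 5.3 The Non-Adaptive Tester

> **The TwoChecks Tester.**
>
> 1. Draw $\lceil\kappa/\varepsilon\rceil$ pairs and $\lceil\kappa/\varepsilon^{1/3}\rceil$ points. Check every triple formed by a pair and a point.
> 2. Draw three lists of $s=\lceil\kappa/\varepsilon^{2/3}\rceil$ points. Check every triple among them.

Both checks make $O(1/\varepsilon^{4/3})$ queries. They have the same shape as the two checks that [BKW25] use for general metrics.

Put $\sigma=\varepsilon^{2/3}n$. For a pair $xy$, consider the two balls of radius $M(x,y)$ around $x$ and $y$, and let $b(xy)$ be the size of the larger. For every $b$, each point lies in at most $b$ pairs with $b(xy)\le b$. Call the pair *short* if $b(xy)\le2\sigma$. Call it *lopsided* if it is not short and its smaller ball has size at most $\sigma$.

**Lemma 5.3.** *At least one of the following holds.*

- *(A) There are $\Omega(\varepsilon n^2)$ pairs with weights greater than $\sigma$, such that a pair of weight $b$ lies in at least $b/6$ violating triples, and for every $b$ each point lies in at most $b$ of these pairs of weight at most $b$.*
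- *(B) There are $\Omega(\varepsilon^2n^3)$ violating triples that each contain two short pairs.*

*Proof of soundness assuming Lemma 5.3.* We use a standard second moment bound. Let $H\subseteq[n]^k$ have density $\mu$. Suppose that after fixing any $j$ coordinates, at most a $\Delta_j$ fraction of the completions lie in $H$, where $\Delta_k=1$. Then the product of $k$ independent lists of $s$ random points misses $H$ with probability at most
$$\sum_{j=1}^k\binom kj\frac{\Delta_j}{\mu s^j}. \tag{5}$$
Indeed, the number of hits has mean $\mu s^k$. Pairs of index tuples that agree in exactly a given set of $j\ge1$ coordinates add at most $s^{2k-j}\mu\Delta_j$ to the variance. Chebyshev's inequality gives (5).

Suppose (A) holds. If half of the pairs have weight at least $\varepsilon^{1/3}n$, then the first check draws such a pair and a point completing it to a violation, with probability at least $2/3$. Otherwise apply (5) to the remaining pairs, with $k=2$, $\mu=\Omega(\varepsilon)$ and $\Delta_1=\varepsilon^{1/3}$. The first two lists contain one of these pairs except with probability $O(1/\kappa)$. The third list then misses its at least $\sigma/6$ completing points with probability at most $\exp(-\kappa/6)$.

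Suppose (B) holds. Each point lies in at most $2\sigma$ short pairs. So (5) applies with $k=3$, $\mu=\Omega(\varepsilon^2)$, $\Delta_1=O(\varepsilon^{4/3})$ and $\Delta_2=O(\varepsilon^{2/3})$. The second check fails with probability $O(1/\kappa)$. ∎

*Proof of Lemma 5.3.* If half of $\mathcal T$ has $b_t>\sigma$, then the corresponding pairs $x_tz_t$, with weights $b_t$, satisfy (A).

A lopsided pair $xy$ forms a violating triple with every point that lies in its larger ball but not its smaller one. There are at least $b(xy)/2$ such points. So (A) also holds if there are at least $|\mathcal T|/100$ lopsided pairs.

Assume that neither case occurs. Let $l_x$ count the lopsided pairs containing $x$. Call $t$ *spoiled* if $b_t\le6l_x$ for some $x\in t$. By Claim 5.2, at most $6\sum_xl_x<|\mathcal T|/4$ triples are spoiled. So at least $|\mathcal T|/4$ triples are unspoiled and have $b_t\le\sigma$.

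For such a triple $t$, at least $b_t/2\ge\varepsilon n/48$ points $y\in Y_t$ form no lopsided pair with a point of $t$. Consider the violating triple that Claim 5.2 gives for $y$. Each of its two sides of length at most $r_t$ has an endpoint in $t$, whose ball has size at most $\sigma$. Such a side either lies inside $t$ or is not lopsided, and in both cases it is short.

By edge-disjointness, each triple arises from at most three choices of $(t,y)$. This proves (B). ∎

### 5.4 Tree Metrics

We use the classical reduction to ultrametrics through a base point. Put
$$h(i)=M(1,i),\qquad g(i,j)=h(i)+h(j)-M(i,j),$$
and let $U(i,j)=\exp(-g(i,j))$ for $i\ne j$, with zero diagonal. In a tree metric, $g(i,j)/2$ is the length of the common part of the paths from point $1$ to $i$ and to $j$. So $U$ is an ultrametric, and
$$0\le g(i,j)\le2\min(h(i),h(j)). \tag{6}$$
The tester checks (6) on $O(1/\varepsilon)$ random pairs and runs an $\varepsilon/2$-tester on $U$. A query to $U$ costs three queries to $M$.

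For soundness, suppose that (6) fails on fewer than $\varepsilon n^2/2$ entries, and that $U$ differs from an ultrametric $U'$ on fewer than $\varepsilon n^2/2$ entries. For $i\ne j$, define
$$g'(i,j)=\max\big\{0,\ \min\{-\ln U'(i,j),\,2h(i),\,2h(j)\}\big\}.$$
Then $g'$ satisfies (6), and $g'(i,j)\ge\min\{g'(i,k),g'(j,k)\}$ for distinct $i,j,k$.

Take a segment of length $h(i)$ for each $i$, and identify the initial parts of length $g'(i,j)/2$ of segments $i$ and $j$. The last inequality makes these identifications consistent, so the result is a tree. The far ends of segments $i$ and $j$ are at distance $h(i)+h(j)-g'(i,j)$. This tree metric differs from $M$ on fewer than $\varepsilon n^2$ entries.

Thus an $\varepsilon$-far input fails one of the two tests with probability at least $2/3$. This completes the proof of Theorem 4. ∎
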